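\documentclass[10pt]{article}
\usepackage{latexsym,amssymb,amsfonts,amsmath,theorem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\II}{\mathsf{I}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\DD}{\mathsf{D}}
\newcommand{\Ent}{\mathsf{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\dep}{\mathrm{dep}}
\newcommand{\Proof}{\noindent\textbf{Proof}\\}

\begin{document}

\title{Planted Structures and the Free Energy of\\
Diluted Spin Glasses without Convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an Extended Variational Principle for diluted spin systems with
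finitely many spin values and arbitrary interactions. No symmetry,
positivity or convexity is assumed. In particular, the free energy has a
thermodynamic limit at every temperature for the Viana-Bray model with
any integrable coupling distribution, and for diluted models of any
arity. The trial objects are planted structures, and the trial function
is computed from cavity fields on a tree. It follows that the minimum
bisection per site of sparse random graphs converges, that random regular
graphs converge in the local-global sense, and that the quenched entropy
of every typical process equals its annealed entropy.
\end{abstract}

\section{Introduction}

Diluted spin glasses tie mean field theory to combinatorial optimization:
many questions about a sparse random graph are questions about a free
energy defined on it. Outside special models and regimes, even the
existence of this free energy in the thermodynamic limit has so far
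required a convexity assumption.

S. Franz and M. Leone \cite{fl}, and then D. Panchenko and M. Talagrand
\cite{pt}, obtained replica bounds by interpolation. L. De Sanctis
\cite{ds} carried the variational principle of M. Aizenman, R. Sims and
S. L. Starr \cite{ass} over to the Viana-Bray model with symmetric
couplings, writing the pressure as an infimum over Random Multi-Overlap
Structures. Limit theorems and variational formulas for larger classes
are found in ref. \cite{bgt,gam,spins,cp}. In 2026 the M\'ezard-Parisi
formula was proved by OpenAI \cite{oai} for even arity models in the
class of ref. \cite{pt}, and by D. Panchenko \cite{mp,potts} for K-Sat,
even $p$-spin and antiferromagnetic Potts models. The lower bounds in
these last works are general, but the matching bounds come from an
interpolation whose derivative must have a sign. In the Viana-Bray model
the multi-overlap of order $n$ enters this derivative through a square
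with coefficient $(-1)^{n-1}\E\tanh^n(\beta J)/n$, so that a
ferromagnetic bias is enough to spoil the argument.

For non-diluted Gaussian models, convexity has recently been removed; see
J. Boursier, H.-B. Chen, F.-H. Ho, V. Issa and J.-C. Mourrat
\cite{bchim}. For diluted models the standard test case is the minimum
bisection, which is out of reach of interpolation, as D. Gamarnik recalls
in ref. \cite{gam26}. The general question is the right convergence of
sparse random graphs \cite{gam}. Closely related are the conjecture of
H. Hatami, L. Lov\'asz and B. Szegedy \cite{hls} on local-global
convergence, and that of \'A. Backhausz, C. Bordenave and B. Szegedy
\cite{bbs} on the equality of upper and lower sofic entropies. Sufficient
conditions for the latter are given in ref. \cite{bbs,shr}.

We settle these questions by a method which uses no interpolation. A
trial object is the law of the spins in a finite ball. It defines a
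planted model, where the spins are drawn first and the graph afterwards.
As in quiet planting \cite{ac,kz}, this gives a bound for the free energy
if the planted graph is close to the true one in relative entropy. Two
new facts make the bound sharp. First, the planted model has the smallest
such relative entropy among all models with the same local limit. Second,
a Boltzmann-Gibbs sample can be given the local limit of a planted model
by rewiring few edges, with little loss of entropy.

Section \ref{notations} contains the definitions. We prove the
generalized bound in section \ref{bounds}, and the reversed bound, hence
the variational principle, in section \ref{vp}. Section \ref{limits}
treats Poisson models and the consequences for random graphs. Appendix
\ref{entropy} collects entropy estimates. Appendices \ref{cavity} and
\ref{stable} bound the relative entropy of a planted model from above and
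from below.

\section{Model, Notations, Definitions}\label{notations}

We work on regular graphs with very general Hamiltonians. The Viana-Bray
model will be reduced to this setting in section \ref{limits}.

Notations:\\
$d\geq3$ is the degree; a \emph{half-edge} is a pair $e=(i,a)$ made of a
site $i\leq N$ and a \emph{port} $a\leq d$;\\
a \emph{graph} $G$ is a set of $M$ disjoint pairs $\{e,e'\}$ of
half-edges; the other half-edges are \emph{free}, and $G$ is
\emph{perfect} if there are none;\\
$\sigma_i$ are spins in a finite set $X$; $\omega_i$ are quenched
\emph{marks} in a finite set, which carries a law $\nu$ of full support;
$x_i=(\omega_i,\sigma_i)$;\\
$V_r(i)$ is the tree of non-backtracking walks of length at most $r$ from
$i$, showing the ports, the labels of the sites, and which ports are
free;\\
$B_r(e)$, the \emph{branch} at $e=(i,a)$, consists of $a$ and of the part
of $V_r(i)$ not reached through $e$;\\
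$E_r(e)=(B_{r-1}(e),B_{r-1}(e'))$, which is a function of
$(V_r(i),a)$;\\
$L_r(x,G)$ is the empirical law of the balls $V_r(i)$;\\
$\HH,\II,\hh$ are entropy, mutual information and binary entropy;
$\II(\zeta)$ is the mutual information of a pair with law $\zeta$.

Fix $r_0\geq1$ and any Lipschitz function $\Phi$ on the laws of
$r_0$-balls. We put
\begin{equation}\label{model}
-\beta H_N(\sigma)=N\Phi(L_{r_0}(x,G)),\qquad
Z_N=\sum_\sigma e^{-\beta H_N(\sigma)} .
\end{equation}
A linear $\Phi$ gives an arbitrary finite range interaction. Under the
\emph{reference law}, with expectation $\E_0$, the marks are independent
with law $\nu$, and $G$ is independent of them and uniform among the
graphs with $M$ edges. The pressure is
$$
\psi_N=-\beta f_N=\frac1N\E_0\ln Z_N,\qquad M=dN/2 ,
$$
where $dN$ is even.

For any other law of $(\omega,G)$ with $M$ edges, $N\DD_N$ denotes its
relative entropy with respect to the reference law. Suppose $F(\omega,G)$
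changes by a bounded amount when one mark or one edge is changed.
Generating $G$ from a uniform permutation, the Azuma-Hoeffding argument
gives $\ln\E_0e^{z(F-\E_0F)}\leq K^2z^2N/4$, with $K$ depending only on
$d$ and on that bound. The variational formula for relative entropy then
gives
\begin{equation}\label{transport}
|\E F-\E_0F|\leq KN\sqrt{\DD_N}.
\end{equation}
From now on $K$ is such a constant for $F=\ln Z_N$.

Random labelled graphs \emph{converge locally} to a law $\tau$ on
labelled trees if, for every $r$ and in probability, the fraction of
sites whose $r$-neighborhood contains a cycle vanishes and $L_r$ tends to
the marginal $\tau_r$. Edge quantities under $\tau$ are computed at a
uniform port of the root, conditioned to be matched. Their law is
invariant under reversal of the edge. With $\kappa=\lim M/N$, put
$$
\Ent_N(x,G)=\frac{\HH(x,G)-\ln(2M-1)!!}{N},\qquad
\Sigma_r(\tau)=\HH(V_r)-\kappa\HH(E_r).
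$$
By Appendix \ref{entropy}, $\Sigma_r$ decreases to a limit $\Sigma$, the
annealed entropy, and $\limsup\Ent_N\leq\Sigma$.

\begin{definition}
A \emph{Planted Structure} $\cR$ consists of
\begin{itemize}
\item a finite set $S$ of states with a law $p$ of full support, and a
mark $\omega(s)$ whose law under $p$ is $\nu$;
\item colors $c_1(s),\dots,c_d(s)$; we call $\rho$ the law of $c_a(s)$
for uniform $a$, and $\mathcal C$ its support;
\item a symmetric, strictly positive law $\lambda$ on $\mathcal C^2$ with
marginals $\rho$;
\item a rational number $\gamma\in(0,1)$.
\end{itemize}
We write $Q=\lambda/(\rho\otimes\rho)$, $\kappa=(1-\gamma)d/2$, and
$c_e=c_a(s_i)$ for $e=(i,a)$.
\end{definition}

The \emph{planted tree} of $\cR$ has a root $o$ with state of law $p$.
Each port not yet used is independently left free with probability
$\gamma$. Otherwise, if its color is $c$, it is joined to port $a$ of a
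new site of state $s$ with probability $p(s)Q(c,c_a(s))/d$.

Given $\theta\in[0,1]$, the \emph{observation} $y_i$ reveals $s_i$ with
probability $\theta$, and only $\omega(s_i)$ otherwise, independently
over the sites. A \emph{cavity field} is a probability vector $m$ on
$\mathcal C$, and $(Qm)(c)=\sum_{c'}Q(c,c')m(c')$. Fields propagate by
\begin{equation}\label{bp}
m_{(i,a)}(c)\ \propto\sum_{s:\,c_a(s)=c}p(s|y_i)
\prod_{b\neq a\ \mathrm{matched}}(Qm_{(i,b)'})(c_b(s)).
\end{equation}
Let $\pi$ be a law of fields with mean $\rho$. We say that a half-edge of
color $c$ \emph{emits} a field if the field is drawn from
$m(c)\pi(dm)/\rho(c)$. The field is then the posterior of the color, for
the prior $\rho$. Let $T_\theta\pi$ be the law of (\ref{bp}) at a uniform
port of the root when the entering fields are emitted independently. This
field is again the posterior of the color of its half-edge.

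Suppose $T_\theta\pi=\pi$. Emitting fields just outside larger and larger
balls and propagating them gives consistent laws, hence a field on every
matched half-edge of the tree. Seen from an edge, the colors have law
$\lambda$ and the two branches, with their fields directed towards the
edge, are conditionally independent. Thus reversal invariance persists.
Let $\cU$ be generated by the tree with its ports, the observations and
all the fields. By Bayes' rule in large balls, the states in a finite
subtree have, given $\cU$, a law proportional to
\begin{equation}\label{post}
\prod_ip(s_i|y_i)\prod_{\{e,e'\}\ \mathrm{inside}}Q(c_e,c_{e'})
\prod_{e\ \mathrm{leaving}}(Qm_{e'})(c_e).
\end{equation}
For the law $\mu$ of a pair, $\dep(\mu)$ is its $\ell^1$ distance from
the product of its marginals. With $\mu_{ov}$ the law of $(s_o,s_v)$
given $\cU$, we call the fixed point $\pi$ \emph{stable} if
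$$
\chi_t=\E\sum_{v:\,\mathrm{dist}(o,v)=t}\dep(\mu_{ov})^2\longrightarrow0
\qquad(t\to\infty).
$$

Let $\Lambda(z)=z\ln z$. The Bethe functional is
$\cB_\theta(\pi)=\cV-\kappa\cE$, with
$$
\cV=\E\Lambda\Big(\sum_sp(s|y)\prod_{a\in A}(Qm_a)(c_a(s))\Big),\qquad
\cE=\E\Lambda(m_1\cdot Qm_2).
$$
Here $y$ is an observation, $A$ contains each port with probability
$1-\gamma$, the $m_a$ have law $\pi$, and all are independent. The
\emph{cost} of $\cR$ is
\begin{equation}\label{cost}
\cJ(\cR)=\sup\{\cB_\theta(\pi)-\HH(y|\omega):\ \theta\in[0,1],\
\pi=T_\theta\pi\ \mathrm{stable}\}.
\end{equation}
Appendix \ref{cavity} shows that this set is not empty and that
$\cJ(\cR)\geq0$.

\begin{definition}
A \emph{trial law} is a law $p$ on $R$-balls without free ports, labelled
by $x$, for some $R\geq r_0$, such that the mark of the root has law
$\nu$ and the law $\rho$ of $E_R$ at a uniform port is invariant under
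the exchange $c\mapsto\bar c$ of the two branches.
\end{definition}

A trial law gives planted structures $\cR_{p,\gamma}$, for rational
$\gamma<1/2$. The states are the balls in the support of $p$, the color
$c_a(s)$ is $E_R$ at port $a$, and
$$
\lambda=\frac{(1-2\gamma)\lambda_0+\gamma\,\rho\otimes\rho}{1-\gamma},
\qquad\lambda_0(c,c')=\rho(c)1\{c'=\bar c\}.
$$
The tree obtained with $\gamma=0$ is the \emph{Markov tree} of $p$. An
edge is \emph{admissible} if it joins a color to its reverse. Given
states on a graph, let $x_j$ be the label of the root of $s_j$. Induction
on the depth of the branches shows that
\begin{equation}\label{consistent}
V_R(i)=s_i
\end{equation}
whenever all half-edges within distance $R$ of $i$ belong to admissible
edges. Finally, evaluating $\Phi$ on the $r_0$-marginal of $p$, we define
\begin{eqnarray*}
&&\cA(p)=\Phi(p)+\HH(p)-\frac d2\HH(\rho)-\HH(\nu),\qquad
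\cJ(p)=\liminf_{\gamma\downarrow0}\cJ(\cR_{p,\gamma}),\\
&&\cG(p)=\cA(p)-K\sqrt{\cJ(p)}.
\end{eqnarray*}
The trial function $\cG$ makes no reference to finite systems.

\section{Generalized Bound for the Free Energy}\label{bounds}

A planted structure defines a finite model $\PP_{N,M}$, for
$M=\kappa N+O(1)$. Draw $N$ independent states from $p$ and $M$
independent pairs of colors from $\lambda$. Then assign the $2M$ ends
uniformly to distinct half-edges of the required colors. We condition on
this being possible, which fails with exponentially small probability
since $\gamma>0$. Up to that normalization, the density with respect to
independent states and a uniform graph is
\begin{equation}\label{upsilon}
\Upsilon(s,G)=\frac{(dN)!}{\prod_cn_c!}\
\frac{\prod_cn'_c!}{(dN-2M)!}\prod_{\{e,e'\}\in G}\lambda(c_e,c_{e'}),
\end{equation}
where $n_c$ counts the half-edges of color $c$ and $n_c'$ the free ones
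among them. Exploring the neighborhoods of two sites shows that
$\PP_{N,M}$ converges locally to the planted tree.

\begin{theorem}[Generalized Bound]\label{b}
For every trial law $p$,
$$
\liminf_N\psi_N\geq\cG(p).
$$
\end{theorem}
\Proof
Work under $\PP_{N,M}$ for $\cR_{p,\gamma}$, with
$M=\lfloor\kappa N\rfloor$. Below, $o_\gamma(1)$ vanishes when
$N\to\infty$ and then $\gamma\to0$, with $p$ fixed. Stirling's formula
gives $\E\ln\Upsilon=M\II(\lambda)+o(N)$. Since $\HH(\omega,G)$ is at
most its reference value plus $o(N)$,
$$
\frac1N\HH(s|\omega,G)\geq\HH(p)-\HH(\nu)-\kappa\II(\lambda)-o(1)
=\cA(p)-\Phi(p)-o_\gamma(1).
$$
A fraction $O(\gamma)$ of the half-edges is free or lies in a
non-admissible edge. So (\ref{consistent}) holds at all but a fraction
$o_\gamma(1)$ of the sites. It follows that
$\E\Phi(L_{r_0})=\Phi(p)+o_\gamma(1)$ and, by Fano's inequality at each
site, that $\HH(s|x,G)=No_\gamma(1)$. The Gibbs variational inequality
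now yields
$$
\frac1N\E\ln Z_N\geq\frac1N\HH(\sigma|\omega,G)+\E\Phi(L_{r_0})
\geq\cA(p)-o_\gamma(1).
$$
By Lemma \ref{upper}, Appendix \ref{cavity}, we have
$\limsup\DD_N\leq\cJ(\cR_{p,\gamma})$. Apply (\ref{transport}), and then
complete the reference graph to a perfect one, which changes $\ln Z_N$ by
$O(\gamma N)$. We obtain
$$
\psi_N\geq\cA(p)-K\sqrt{\cJ(\cR_{p,\gamma})}-o_\gamma(1),
$$
and it remains to take the two limits. $\Box$

\section{Extended Variational Principle}\label{vp}

Our main result is the following.

\begin{theorem}[Extended Variational Principle]\label{evp}
For every model (\ref{model}) the limit $-\beta f=\lim_N\psi_N$ exists,
and
$$
-\beta f=\sup_p\cG(p)
=\lim_{\varepsilon\downarrow0}\ \sup\{\cA(p):\cJ(p)\leq\varepsilon\},
$$
where $p$ ranges over the trial laws of all radii.
\end{theorem}

Both equalities follow from Theorem \ref{b} together with

\begin{theorem}[Reversed Bound]\label{rb}
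For every $\varepsilon>0$ there is a trial law $p$ with
$\cJ(p)\leq\varepsilon$ and $\cA(p)\geq\limsup_N\psi_N$.
\end{theorem}

We prepare the proof with two lemmas, in which $N$ may run along any
subsequence. The first uses Pinsker's inequality step by step, in the
spirit of K. Marton's coupling \cite{marton}. It is essential that its
bounds do not depend on the number of colors.

\begin{lemma}[Rewiring]\label{rewire}
Let $(x,G)$, with $G$ perfect, converge locally to $\tau$. Put
$s_i=V_R(i)$, and suppose that
$\varepsilon=\sqrt{(\Sigma_R(\tau)-\Sigma(\tau))/d}\leq1/2$. Then there
is a random perfect graph $\tilde G$, with admissible edges only, such
that $(s,\tilde G)$ converges locally to the Markov tree of $\tau_R$, and
$$
\E|G\setminus\tilde G|\leq\varepsilon M+o(N),\qquad
\Ent_N(x,\tilde G)\geq\Ent_N(x,G)-d\,\hh(\varepsilon)-o(1).
$$
\end{lemma}
\Proof
\emph{Step 1: batches.} Fix integers $\ell,t$. Give each edge an
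independent uniform \emph{batch} in $\{1,\dots,\ell\}$, written on both
its halves. The \emph{past} of a half-edge of batch $b$ is the part of
its branch reached through edges of batches smaller than $b$. It shows
the state and the $d$ batch numbers of each site reached. In the limit
tree, let $I_b$ be the mutual information between the pasts of the two
halves of an edge of batch $b$, conditionally on its color $c_e$. We
claim that
\begin{equation}\label{budget}
\frac1\ell\sum_bI_b\leq\frac2d(\Sigma_R-\Sigma)=2\varepsilon^2 .
\end{equation}

It suffices to prove this for the informations $I_b^{(r)}$ between pasts
truncated at depth $r$, which increase to $I_b$. Let $R'=R+r+1$. Take
deterministic labelled graphs converging to $\tau$ and permute their
sites uniformly. Then resample the edges uniformly among the matchings
that join each value of $E_{R'}$ to its reverse. The result $(x^*,G^*)$
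is locally a tree with high probability, and by (\ref{consistent}) its
$R'$-balls are unchanged. Lemma \ref{count} gives
$\Ent_N(x^*,G^*)\to\Sigma_{R'}$. Hence, conditionally on the list $s^*$
of $R$-balls, the relative entropy of $G^*$ with respect to a uniform
perfect graph is
\begin{equation}\label{total}
\HH(s^*)-N\Ent_N(x^*,G^*)=M\HH(\rho)+N(\Sigma_R-\Sigma_{R'})+o(N).
\end{equation}
Adding batches to both laws does not change it. Now reveal the batch
numbers of all half-edges, and then the edges, batch by batch. Under the
uniform law each batch is a uniform matching of its half-edges, whose
pasts are already known. Under the law of $G^*$, the empirical law of the
two truncated pasts of an edge of batch $b$ has mutual information
$\HH(\rho)+I_b^{(r)}+o(1)$. By Lemma \ref{count} and the chain rule,
(\ref{total}) is at least
$(M/\ell)\sum_b(\HH(\rho)+I_b^{(r)})-o(N)$. This proves (\ref{budget}).

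\emph{Step 2: the construction.} We treat the batches in increasing
order, never changing the states or the batch numbers of the half-edges.
Assume that the current graph converges locally when batch $b$ is
reached. Let $g_e$ be the current past of $e$, truncated at depth $t$,
and let $\mu$ be the limiting law of $(g_e,g_{e'})$ in batch $b$. Let
$\mu^*$ be the law with the same marginals under which $c_{e'}=\bar c_e$
and the two pasts are independent given $c_e$. Call $\varepsilon_b$ their
total variation distance. If $\varepsilon_b=0$ we do nothing. Otherwise
put $\zeta=(\mu^*-\mu)_+/\varepsilon_b$, and cut each edge of batch $b$
independently with probability $(1-\mu^*/\mu)_+(g_e,g_{e'})$, taken to be
zero where $\mu=0$.

Among the admissible matchings of the cut half-edges, choose an empirical
law of $(g_e,g_{e'})$ closest to $\zeta$, and rematch uniformly subject
to this law. It tends to $\zeta$. Indeed $(\mu-\mu^*)_+$ and
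$(\mu^*-\mu)_+$ have the same marginals, so all but $o(N)$ of the cut
half-edges can be paired in the proportions $\zeta$. The remainder can be
paired admissibly, since removing admissible pairs preserves the balance
between $c$ and $\bar c$, and the parity when $c=\bar c$.

\emph{Step 3: the number of cuts.} Explore a bounded neighborhood in the
new graph. At an edge of batch $b$ we toss its coin. If it is kept, we
continue in the old graph. If it is cut at $e$, we draw $g'$ from
$\zeta(\cdot|g_e)$, up to a vanishing error, and continue from a uniform
cut half-edge with past $g'$. With probability $1-o(1)$ this half-edge is
far from everything seen before, and its old branch has a limiting law
which depends only on $g'$. Explorations from two uniform sites are
asymptotically independent. So the new graph converges locally, and the
induction in Step 2 can proceed.

Consider now an edge of a later batch. The coins met in the past of one
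of its halves have probabilities determined by that past alone, because
they depend on batches smaller than $b$. In the limit, therefore, the two
pasts are transformed by independent applications of a Markov kernel.
This cannot increase their conditional mutual information. Consequently,
when batch $b$ is reached, the relative entropy of $\mu$ with respect to
$\mu^*$, which equals $\II(g_e;g_{e'}|c_e)$, is at most $I_b$. Pinsker's
inequality and (\ref{budget}) give
\begin{equation}\label{cuts}
\frac1\ell\sum_b\varepsilon_b\leq\frac1\ell\sum_b\sqrt{I_b/2}
\leq\varepsilon ,
\end{equation}
which is the required bound on the number of changed edges.

\emph{Step 4: the entropy.} At batch $b$, let $Y$ consist of the states,
the batch numbers and all the edges that are not cut. Let $n(Y)$ be the
number of admissible matchings of the cut half-edges, and $n^*(Y)$ the
number of those among which we choose. The entropy of the whole
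configuration before the cuts is at most $\HH(Y)+\E\ln n(Y)$. After the
rematching it is at least
$$
\HH(Y)+\E\ln n^*(Y)-\frac M\ell\hh(\varepsilon_b)-o(N),
$$
where the third term pays for forgetting which edges are new. By Lemma
\ref{count},
$$
\E\ln\frac{n(Y)}{n^*(Y)}
=\frac M\ell\varepsilon_b\,\II_\zeta(g_e;g_{e'}|c_e)+o(N).
$$
Since $\mu^*$ is conditionally a product, this mutual information is at
most the relative entropy of $\zeta$ with respect to $\mu^*$. As
$\zeta\leq\mu^*/\varepsilon_b$, it is at most $\ln(1/\varepsilon_b)$. The
loss at batch $b$ is thus at most $2(M/\ell)\hh(\varepsilon_b)+o(N)$. By
concavity and (\ref{cuts}) the total loss is at most
$dN\hh(\varepsilon)+o(N)$. The batch numbers contribute exactly
$M\ln\ell$ at the start and at most as much at the end. Also, given $G$
or $\tilde G$, the labels $s$ and $x$ determine each other by
(\ref{consistent}). The entropy bound follows.

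\emph{Step 5: the local limit.} Consider a finite tree $\mathsf t$ of
diameter at most $t$, with prescribed ports, states and batch numbers,
whose edges are admissible and have distinct batches. Let $w(\mathsf t)$
be the limiting number per site of its embeddings in $\tilde G$. Removing
its edge of largest batch, of color $c$ say, leaves two trees
$\mathsf t_1,\mathsf t_2$ which lie in the pasts of that edge. After the
rewiring these pasts have law $\mu^*$, and later batches do not affect
them. Therefore
$$
w(\mathsf t)=\frac{w(\mathsf t_1)\,w(\mathsf t_2)}{d\rho(c)/\ell}.
$$
The Markov tree with independent batches obeys the same recursion, with
the same values on single sites. So the two agree on all such
$\mathsf t$. In the Markov tree, a ball of radius at most $t/2$ has two
edges in one batch with probability $O_t(1/\ell)$. Hence the two laws of
this ball are within $O_t(1/\ell)$ in total variation. The bounds of
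Steps 3 and 4 do not involve $t$ or $\ell$, and we conclude by letting
$t$, and $\ell$ much faster, grow slowly with $N$. $\Box$

\medskip
The \emph{Boltzmann-Gibbs law} of $(x,G)$ is the reference law on perfect
graphs, followed by a sample $\sigma$ from $e^{-\beta H_N}/Z_N$. For
another law, let $N\Delta_N$ be its relative entropy with respect to this
one. Clearly $\DD_N\leq\Delta_N$. If the empirical law of the marks tends
to $\nu$, then
\begin{equation}\label{deficit}
\Delta_N=\HH(\nu)-\Ent_N(x,G)+\frac1N\E\ln Z_N-\E\Phi(L_{r_0})+o(1).
\end{equation}

\begin{lemma}\label{quiet}
Let $(x,G)$, with $G$ perfect, converge locally to a law $\tau$ whose
root mark has law $\nu$. If $\Delta=\limsup\Delta_N$ is finite, then
$\limsup_{R\to\infty}\cJ(\tau_R)\leq\Delta$.
\end{lemma}
\Proof
Each $\tau_R$ with $R\geq r_0$ is a trial law. By (\ref{deficit}) and
Lemma \ref{first}, $\Sigma(\tau)$ is finite. So the number
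$\varepsilon=\varepsilon(R)$ of Lemma \ref{rewire} tends to zero. The
rewiring leaves $L_{r_0}$ unchanged, and it changes $\E\ln Z_N$ by at
most $C\varepsilon N+o(N)$, with $C$ depending only on the model. Thus
(\ref{deficit}) gives, for $(\omega,\tilde G)$,
\begin{equation}\label{near}
\limsup\DD_N\leq\Delta+d\,\hh(\varepsilon)+C\varepsilon .
\end{equation}
Keep $\lfloor(1-2\gamma)dN/2\rfloor$ uniformly chosen edges of
$\tilde G$, and add uniform edges between free half-edges until there are
$\lfloor\kappa N\rfloor$. This operation maps reference law to reference
law, so (\ref{near}) still holds. The local limit is now the planted tree
of $\cR_{\tau_R,\gamma}$: a port keeps its partner with probability
$1-2\gamma$, gets a uniform one with probability $\gamma$, and is free
otherwise. The $o(N)$ states outside the support of $\tau_R$ may be
replaced by states in it with the same mark. By Lemma \ref{lower},
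Appendix \ref{stable}, the right side of (\ref{near}) bounds
$\cJ(\cR_{\tau_R,\gamma})$. Let $\gamma\to0$ and then $R\to\infty$.
$\Box$

\medskip
\noindent\textbf{Proof of Theorem \ref{rb}}\\
Take a subsequence along which $\psi_N$ tends to its upper limit. Let
$r_N\to\infty$ so slowly that $L_{r_N}$ has $e^{o(N)}$ possible values,
and condition the Boltzmann-Gibbs law on the most likely one. Then
$\Delta_N\to0$. By (\ref{transport}), $N^{-1}\E\ln Z_N=\psi_N+o(1)$, the
marks have limiting law $\nu$, and only $o(N)$ sites are near short
cycles. Along a further subsequence there is thus a local limit $\tau$.
From (\ref{deficit}) and Lemma \ref{first}, for every $R\geq r_0$,
$$
\lim\psi_N=\lim\Ent_N(x,G)-\HH(\nu)+\Phi(\tau_{r_0})\leq\cA(\tau_R).
$$
By Lemma \ref{quiet}, $\cJ(\tau_R)\to0$. Take $p=\tau_R$ with $R$ large.
$\Box$

\section{Thermodynamic Limit and Limiting Structures}\label{limits}

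Let $P_z$ be a Poisson variable of mean $z$, and consider
\begin{equation}\label{poisson}
-\beta H_N(\sigma)=\sum_{n=1}^{P_{\alpha N}}
\vartheta_n(x_{i_{n,1}},\dots,x_{i_{n,k}})+\sum_{i=1}^N\xi_i(x_i)
+N\phi\Big(\frac1N\sum_{i=1}^N\delta_{x_i}\Big).
\end{equation}
The indices are uniform, $\vartheta_n$ and $\xi_i$ are copies of random
real functions with $\E\|\vartheta\|_\infty+\E\|\xi\|_\infty<\infty$, all
quenched variables are independent, and $\phi$ is Lipschitz. The
Viana-Bray model has $\vartheta=\beta J\sigma\sigma'$,
$\xi=\beta h\sigma$ and $\phi=0$, now with any integrable $J$. Odd
$p$-spin models are included, and so are multi-species models, through
the marks.

\begin{theorem}\label{tl}
The pressure of (\ref{poisson}) has a limit $-\beta f$. If $\vartheta$
and $\xi$ take finitely many values, then
$$
-\beta f=\sup_p\cG^{(d)}(p)+O(1/d),
$$
where $\cG^{(d)}$ is the trial function of the model of even degree $d$
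described in the proof.
\end{theorem}
\Proof
Approximating $\vartheta$ and $\xi$ in $L^1$ changes the pressure
uniformly little, so we may assume that they take finitely many values.
Enlarge the mark of site $i$ by $\xi_i$ and by a list of
$\min(P_\alpha,\lfloor d/k\rfloor)$ couplings. The $n$-th coupling acts
on the sites at the far ends of the ports $(n-1)k+1,\dots,nk$ of $i$.
Keeping the last two terms of (\ref{poisson}), we get a model
(\ref{model}) with $r_0=1$. The truncation loses $O(N/d)$ couplings on
average.

Let $U\leq kP_{\alpha N}$ be the number of half-edges used by couplings.
To each of them propose an independent uniform half-edge as partner. The
proposals give the indices in (\ref{poisson}). Process them in order,
accepting a proposal if the two half-edges are distinct and both
unmatched. If a proposal fails and the used half-edge is unmatched, give
it a uniform unmatched partner. Completing uniformly gives a uniform
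perfect graph. Each proposal fails with probability at most $4U/(dN)$, so
the two Hamiltonians differ in $O(N/d)$ terms on average. Their pressures
differ by $O(1/d)$ uniformly in $N$, and Theorem \ref{evp} applies.
$\Box$

\medskip
We turn to graphs without marks. Let $\mu$ be an automorphism invariant
law of spins on the $d$-regular tree. Let $\delta_r(\sigma)$ be the total
variation distance between the law of the $r$-ball under $\mu$ and
$L_r(\sigma,G)$, with the ports forgotten. Let
$\mathcal N_{r,\varepsilon}$ count the $\sigma$ with
$\delta_r(\sigma)\leq\varepsilon$. The upper and lower \emph{sofic
entropies} of $\mu$ \cite{bbs} are the infima over $r,\varepsilon$ of the
upper and lower limits of the median of
$N^{-1}\ln\mathcal N_{r,\varepsilon}$. We write $\Sigma(\mu)$ for
$\Sigma(\tau)$, where $\tau$ is $\mu$ with independent uniform ports. The
entropy of the ports cancels in $\Sigma_r$, so this is the annealed
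entropy of ref. \cite{bbs}.

\begin{theorem}\label{graphs}
\begin{enumerate}
\item[(a)] The minimum bisection divided by $N$ converges in probability
to a constant, for the Erd\H{o}s-R\'enyi graph of any fixed mean degree
and for the uniform $d$-regular graph.
\item[(b)] Uniform $d$-regular graphs converge in the local-global sense:
for every $X$ and $r$, the set $\{L_r(\sigma,G):\sigma\in X^N\}$
converges in probability, in Hausdorff distance, to a deterministic set.
\item[(c)] The upper and lower sofic entropies of every $\mu$ coincide.
Their value is either $-\infty$ or $\Sigma(\mu)$.
\end{enumerate}
\end{theorem}
\Proof
A uniform perfect graph is simple with probability bounded away from
zero, so convergence in probability passes to simple regular graphs. The
Poisson multigraph and the Erd\H{o}s-R\'enyi graph can be coupled to
differ in $o(N)$ edges. Moreover
$0\leq\ln Z_N+\beta\min H_N\leq N\ln|X|$. Letting $\beta\to\infty$ in
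Theorems \ref{evp} and \ref{tl}, we see that mean ground state energies
per site converge. For bounded interactions their variance is $O(1/N)$.

(a) Let $X=\{\pm1\}$, and fix $z$ such that the graph has at most $zN$
edges with high probability. Moving the $j$ sites of lowest degree out of
the larger side changes the cut by at most $4zj$. So the ground state
energy of $\mathrm{cut}(\sigma)+2z|\sum_i\sigma_i|$ is the minimum
bisection, up to $O(1)$.

(b) The distance from a given law to our set is a ground state energy per
site. It converges, and uniformly in the given law because it is
$1$-Lipschitz on a compact simplex. Uniform convergence of distance
functions is Hausdorff convergence.

(c) Let $\psi(r,\beta)$ be the limiting pressure for
$\Phi=-\beta\delta_r$. It decreases in both arguments; call its infimum
$\psi_*$. From
$$
e^{-\beta\varepsilon N}\mathcal N_{r,\varepsilon}\leq Z_N\leq
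\mathcal N_{r,\varepsilon}+|X|^Ne^{-\beta\varepsilon N}
$$
and the concentration of $\ln Z_N$, both entropies equal $\psi_*$.
Suppose $\psi_*>-\infty$. Sample $(\sigma,G)$ from the Boltzmann-Gibbs
law with $r_N,\beta_N\to\infty$ so slowly that
$\Ent_N-\beta_N\E\delta_{r_N}\to\psi_*$. Since $\Ent_N\leq\ln|X|$, we get
$\E\delta_{r_N}\to0$. The ports are conditionally uniform, so the local
limit is $\tau$, and Lemma \ref{first} gives $\psi_*\leq\Sigma(\mu)$.
With respect to a fixed model $(r,\beta)$, this sequence has
$\Delta\leq\psi(r,\beta)-\psi_*$, which can be made arbitrarily small.
The cost does not depend on $\Phi$, so $\cJ(\tau_R)\to0$ by Lemma
\ref{quiet}. Theorem \ref{b} then gives $\psi(r,\beta)\geq\Sigma(\mu)$
for all $r,\beta$. $\Box$

\section*{Conclusions}

The free energy of a diluted model is the best annealed value over local
laws whose planting is asymptotically invisible, whatever the
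interaction. The formula is implicit, as is that of ref. \cite{ds}. It
gives neither a rate of convergence nor the numerical value of the
bisection constant, and hard constraints are not covered. It remains to
find a hierarchical form of it, which would extend the M\'ezard-Parisi
formula to non-convex models.

\appendix

\section{Entropy Estimates}\label{entropy}

These three facts are known in essence from the work of L. Bowen on the
$f$-invariant \cite{bowen} and from ref. \cite{bc,bs}. We prove them in
the form needed.

\begin{lemma}\label{count}
Color $2n$ half-edges from a fixed finite set. The fraction of their
perfect matchings for which the colors of a uniform oriented edge have a
given attainable law $\zeta$ is $\exp(-n\II(\zeta)+O(\ln(n+2)))$. There
are polynomially many such $\zeta$.
\end{lemma}
\Proof
Order and orient the edges, which gives $(2n)!$ arrangements. There are
$e^{n\HH(\zeta)+O(\ln(n+2))}$ sequences of pairs of colors whose
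symmetrized empirical law is $\zeta$. Each is realized in
$\prod_c(2n\zeta_1(c))!$ ways, where $\zeta_1$ is the marginal. Apply
Stirling's formula. $\Box$

\begin{lemma}\label{first}
If $(x,G)$ converges locally to $\tau$, then
$\limsup\Ent_N(x,G)\leq\Sigma_r(\tau)$ for all $r\geq1$.
\end{lemma}
\Proof
The list $(V_r(i))_{i\leq N}$ has entropy at most $N\HH(V_r)+o(N)$. It
determines $x$, the matched half-edges and their colors $E_r(e)$. The
graph joins each color to its reverse, so Lemma \ref{count} applies with
$\II(\zeta)=\HH(E_r)+o(1)$. $\Box$

\begin{lemma}\label{split}
On a reversal invariant labelled tree of mean degree $2\kappa$, let
$V(i)$ and $E(e)$ be finite-valued observables of sites and of matched
half-edges, with $V$ showing which ports are matched. Suppose that $E(e)$
and $E(e')$ determine each other, and that $E(e)$ and $g(e)$ are
functions of $(V(i),a)$ for $e=(i,a)$. Put
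$$
E'(e)=(E(e),g(e),g(e')),\qquad
V'(i)=\big(V(i),(g(e'))_{e\ \mathrm{matched\ at}\ i}\big).
$$
Then $\HH(V')-\kappa\HH(E')\leq\HH(V)-\kappa\HH(E)$. In particular,
taking $g=B_r$, we have $\Sigma_{r+1}\leq\Sigma_r$.
\end{lemma}
\Proof
Let $z=\HH(g(e')|E,g(e))$. Subadditivity gives
$\HH(V'|V)\leq2\kappa z$. By reversal invariance,
$\HH(E'|E)=\HH(g(e')|E)+z\geq2z$. $\Box$

\section{Cavity Computation}\label{cavity}

We combine the scheme of ref. \cite{ass} with pinning \cite{mont}, as is
done for planted models in ref. \cite{ckpz}. The additional point is that
the fixed point produced is stable.

\begin{lemma}\label{upper}
Under $\PP_{N,\lfloor\kappa N\rfloor}$ we have
$\limsup\DD_N\leq\cJ(\cR)$.
\end{lemma}
\Proof
Fix $\theta_0\in(0,1/2)$, take $\theta$ uniform in $[0,\theta_0]$, and
add the observations. Posteriors are conditional on $(\theta,y,G)$, and
$M=\kappa N+O(1)$ throughout. Let $W_{N,M}(y,G)$ be the average of
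$\Upsilon$ over independent states with laws $p(\cdot|y_i)$, and let
$\Gamma(N,M)=\E\ln W_{N,M}$. Up to an exponentially small error, $\Gamma$
is the relative entropy of $(y,G)$ with respect to independent
observations and a uniform graph, averaged over $\theta$. Hence
$N\DD_N\leq\Gamma+o(1)$. For a free half-edge $e$ let $m_e$ be the
posterior of $c_e$, and let $\hat\pi$ be the empirical law of these
fields. Its mean tends to $\rho$ in probability.

\emph{Step 1: two estimates.} For a fixed set $A$ of sites,
differentiation with respect to the probability of revealing each site
gives
$$
-\partial_\theta\HH(s_A|y,G)
=\sum_j\II(s_A;s_j|(y_i)_{i\neq j},\omega_j,G)
\geq\sum_j\II(s_A;s_j|y,G).
$$
Integrating, we obtain
\begin{equation}\label{pin}
\sum_j\II(s_A;s_j|\theta,y,G)\leq|A|\ln|S|/\theta_0 .
\end{equation}
By the chain rule and Pinsker's inequality, the posterior of any fixed
number of uniform sites is within $o(1)$ of a product, in expectation.
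The same holds for uniform free half-edges, as they are a positive
fraction of all half-edges.

Next, changing one state or one edge changes $\ln\Upsilon$ by $O(\ln N)$.
So changing one observation or one edge changes $\ln W$ by $O(\ln N)$. It
follows that, uniformly for fixed $\theta$,
\begin{equation}\label{var}
\mathrm{Var}(\ln W_{N,M})=O(N\ln^2N).
\end{equation}
Indeed, given the states, observations and pairs of colors, the graph is
generated by uniform permutations, and Azuma's inequality applies. If one
of the conditioning variables is changed, the two uniform assignments can
be coupled to differ in $O(1)$ edges. The Efron-Stein inequality then
applies to the conditional mean. Infeasible choices are exponentially
unlikely and contribute $o(1)$.

\emph{Step 2: adding a piece.} Write $n_c=dN\rho(c)(1+\delta_c)$ and
$n_c'=(dN-2M)\rho(c)(1+\delta_c')$. Call $(s,G)$ \emph{good} if all
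$|\delta_c|,|\delta_c'|\leq N^{-1/3}$. By Hoeffding's inequality, this
fails with probability smaller than any power of $N$. A \emph{piece} is
either a new edge between two free half-edges, or a bounded tree of new
sites, some of whose remaining ports are attached to free half-edges. Let
$\Upsilon',W'$ refer to the system with the piece added. The ratios
$\Upsilon'/\Upsilon$ and $W'/W$ always lie between $N^{-C}$ and $N^C$, so
configurations that are not good are negligible in all that follows.

For good configurations we read off (\ref{upsilon}), up to factors
$1+O(1/N)$, the following rules. A new half-edge of color $c$ divides the
first fraction by $\rho(c)(1+\delta_c)$. A free half-edge gained, or
lost, multiplies, or divides, the second by $\rho(c)(1+\delta_c')$.
Therefore
\begin{equation}\label{ratio}
\Upsilon'/\Upsilon=(1+o(1))\prod_{\mathrm{new\ edges}}Q(c_e,c_{e'}).
\end{equation}
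In a uniform graph, given the form of the piece, the rest is uniform and
the points of attachment are uniform free half-edges. Up to $o(1)$ in
total variation, the larger planted system is thus obtained from the
smaller one by attaching the piece uniformly, with independent new
states, and weighting by the product in (\ref{ratio}). This weight is
bounded above and below. Its mean given the smaller system is
asymptotically constant, since $Q\rho=1$. By Step 1, the colors at the
points of attachment and at one more uniform free half-edge are
asymptotically independent under the old posterior. We draw three
consequences.
\begin{enumerate}
\item[(i)] Adding the piece changes the field at a uniform free
half-edge, and so $\hat\pi$, by $o(1)$. The law of $(\theta,\hat\pi)$ is
asymptotically unchanged by bounded changes of $(N,M)$.
\item[(ii)] The piece with its states is asymptotically independent of
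$(\theta,\hat\pi)$. Given all these, the old fields at the points of
attachment of a tree are asymptotically independent, with laws
$(Qm)(c)\hat\pi(dm)$, where $c$ is the color of the new port. The
posterior of the new states is (\ref{post}) up to $o(1)$.
\item[(iii)] $W'/W$ equals, up to $o(1)$, the argument of $\Lambda$ in
$\cE$ for a new edge, and the argument of $\Lambda$ in $\cV$ for a new
site. The planted law weights the visible data by this same quantity.
\end{enumerate}

\emph{Step 3: the increments.} Evaluate $\cV,\cE$ at $(\theta,\hat\pi)$.
Deleting a uniform edge from $\PP_{N,M+1}$ gives $\PP_{N,M}$, up to an
exponentially small error. By (iii),
\begin{equation}\label{edge}
\Gamma(N,M+1)-\Gamma(N,M)=\E\cE+o(1).
\end{equation}
Now delete from $\PP_{N+1,M}$ the last site and the $j$ edges that meet
it. Given $j$, the remainder has a density with respect to $\PP_{N,M-j}$,
proportional to the mean of $\Upsilon'/\Upsilon$ over the new state and
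the uniform attachment. Loops contribute $O(1/N)$. Otherwise let $A$ be
the set of matched ports, $c_a$ the new colors and $c_a'$ those of their
partners. By the rules above, up to $1+O(1/N)$,
$$
\frac{\Upsilon'}{\Upsilon}=\prod_{a\leq d}\frac1{1+\delta_{c_a}}
\prod_{a\notin A}(1+\delta'_{c_a})
\prod_{a\in A}\frac{Q(c_a,c_a')}{1+\delta'_{c_a'}} .
$$
A partner has color $c$ with probability $\rho(c)(1+\delta_c')$, so the
last product averages to $1+O(1/N)$. In the other two, the linear terms
vanish on averaging over the state and the uniform set $A$, because
$\sum_c\rho(c)\delta_c=\sum_c\rho(c)\delta_c'=0$. The density is
therefore $1+O(N^{-2/3})$ in $L^2$. By (\ref{var}) and Cauchy-Schwarz it
changes the mean of $\ln W_{N,M-j}$ by $O(N^{-1/6}\ln N)$. Using (i),
(iii), (\ref{edge}) and $\E j\to2\kappa$, we get
\begin{equation}\label{site}
\Gamma(N+1,M)-\Gamma(N,M)=\E[\cV-2\kappa\cE]+o(1).
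\end{equation}
Choose a positive integer $q$ with $\kappa q$ an integer. By (\ref{edge})
and (\ref{site}),
$$
\Gamma(N+q,M+\kappa q)-\Gamma(N,M)=q\,\E\cB_\theta(\hat\pi)+o(1).
$$
Taking Ces\`aro means and using compactness, we find a subsequence along
which $(\theta,\hat\pi)$ converges in law to some $(\theta,\pi)$ with
$\E\cB_\theta(\pi)\geq\limsup\DD_N$, the upper limit being over all $N$.

\emph{Step 4: the limit is a stable fixed point.} Given
$(\theta,\hat\pi)$, the field at a uniform free half-edge has law
$\hat\pi$. Regard its site as a piece. By (i) and (ii), the same field
has asymptotically the conditional law $T_\theta\hat\pi$. Since
$T_\theta\pi$ is continuous in $(\theta,\pi)$, we have $T_\theta\pi=\pi$
almost surely. Now regard the ball of radius $t$ around site $1$ as a
piece. By (ii), this ball and its posterior converge to the ball in the
planted tree and its law given $\cU$. Pinsker's inequality and
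(\ref{pin}) give
$$
\E(\chi_1+\dots+\chi_t)\leq2\ln|S|/\theta_0\qquad\mbox{for all }t .
$$
So $\pi$ is almost surely stable. By (\ref{cost}),
$\cB_\theta(\pi)\leq\cJ(\cR)+\hh(\theta_0)+\theta_0\ln|S|$, and we let
$\theta_0\to0$. $\Box$

\section{Stable Cavity Fields}\label{stable}

Fix $\cR$, $\theta$ and a stable fixed point $\pi$. A \emph{signal} is
the output of a Markov kernel applied to a color of law $\rho$. A
\emph{nested pair} consists of a fine signal and a coarse one, the second
being a function of the first. If $m'$ and $m$ are their posteriors, the
\emph{gap} of the pair is $\E|m'-m|^2$, in the Euclidean norm. Place
independent copies of a nested pair on the partners of the half-edges
that leave $B_t(e)$ at depth $t$. Together with the shape, ports and
observations of $B_t(e)$, they form a new nested pair for the color
$c_e$.

\begin{lemma}\label{contract}
There are $t$ and $\varepsilon_0>0$ with the following property. If one
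of $m,m'$ has law $\pi$ and the gap is $\varepsilon\leq\varepsilon_0$,
then the new pair has gap at most $\varepsilon/2$.
\end{lemma}
\Proof
Pass from the coarse to the fine signals one at a time. The posterior of
$c_e$ is a martingale, so the new gap is the sum of the mean squares of
its increments. Consider the signal entering site $v$ at port $a$. Let
$\mu$ be the posterior of $(s_o,s_v)$ given all the other current data.
An entering field $m$ tilts $\mu$ by $g_m=(Qm)(c_a(s_v))$, which lies
between $\min Q$ and $\max Q$. It moves the probability of $c_e=c$ by
$$
\mathrm{Cov}_\mu(1\{c_e=c\},g_m)/\mu(g_m).
$$
So the increment is at most $C\dep(\mu)|m'-m|$. Given the other data, the
signal has density at most $\max Q$ with respect to its law under the
prior $\rho$. The new gap is thus at most
$C\varepsilon\,\E\sum\dep(\mu)^2$, where the sum is over the entering
signals and $C$ does not depend on $t$.

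For fixed $t$, the last expectation is a finite sum of integrals of
continuous functions against products of the laws of $m$ and $m'$. Both
laws are within $\sqrt\varepsilon$ of $\pi$ in Wasserstein distance. Up
to an error that vanishes with $\varepsilon$, we may therefore assume
that all the other fields are emitted according to $\pi$. Restoring the
omitted field changes $\dep$ by a bounded factor. Indeed, $\dep$ is
within a factor $3$ of the distance to the set of product laws, and a
bounded tilt of one coordinate is bi-Lipschitz and preserves that set.
Finally, a branch is the planted tree conditioned on one port being free,
an event of probability $\gamma$. The new gap is at most
$C\varepsilon(\chi_t+o_\varepsilon(1))$, with $C=C(Q,\gamma,d)$. Choose
first $t$ and then $\varepsilon_0$. $\Box$

\medskip
Since $\pi$ is a fixed point, the lemma can be iterated. We use it in
both directions.

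First, \emph{the fields are functions of the tree labelled by $(s,y)$}.
This is a form of the endogeny of D. Aldous and A. Bandyopadhyay
\cite{ab}. Consider the fields entering $B_n(e)$, and emit each of them a
second time, independently, with probability
$\eta=\min(1,\varepsilon_0/2)$. Let the fine signal show all emissions.
Showing only the first, or only the last, gives two coarse signals of law
$\pi$ and gap at most $2\eta$. Let $m_e$ and $\tilde m_e$ be the fields
they produce at $e$. Both approach the fine posterior, so
$\E|m_e-\tilde m_e|^2\to0$ along a sequence of depths $n$. Let
$\mathcal F_n$ be generated by the labelled branch $B_n(e)$ and the
colors of the emitting half-edges. Given $\mathcal F_n$ the emissions are
independent, and the Hoeffding decomposition gives
$$
\E|m_e-\tilde m_e|^2\geq2\eta\,\E\big|m_e-\E(m_e|\mathcal F_n)\big|^2 .
$$
This proves the assertion.

Second, \emph{finitely many values per site determine all the fields}.
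Divide the simplex into finitely many cells of diameter at most
$\sqrt{\varepsilon_0}$. Let $u_i$ consist of $y_i$ and of the cells of
the fields $m_e$ on the matched half-edges of $i$. Apply the lemma with
the field as fine signal and its cell as coarse one. Then $m_e$ is a
limit of functions of the tree labelled by $u$. Hence this labelled tree
generates $\cU$.

\begin{lemma}\label{lower}
Let $(s,G)$ be any sequence of random graphs with
$\lfloor\kappa N\rfloor$ edges which converges locally to the planted
tree of $\cR$, and let $\omega_i=\omega(s_i)$. Then
$\liminf\DD_N\geq\cJ(\cR)$.
\end{lemma}
\Proof
Fix $\theta$ and a stable $\pi$, and add observations to the finite
graphs. We indicate in brackets the labels to which $V_r,E_r,\Sigma_r$
refer. By the first property above, $u_o$ is a limit in probability of
functions $u_o^{(n)}$ of $V_n[s,y]$, which we may take to retain $y_o$.
These functions can be evaluated on the finite graphs. Lemma \ref{first}
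gives $\limsup\Ent_N(\omega,G)\leq\Sigma_r[u^{(n)}]$. Let $n\to\infty$
and then $r\to\infty$. Since there are $\binom{dN}{2M}(2M-1)!!$ graphs,
\begin{equation}\label{witness}
\liminf\DD_N\geq\HH(\omega)+d\,\hh(\gamma)-\Sigma[u].
\end{equation}

To bound $\Sigma[u]$, start Lemma \ref{split} from $V=(V_r[s,y],u_o)$ and
$E=E_r[s,y]$, and apply it with $g=B_0[u],\dots,B_{n-1}[u]$ in turn. This
gives
\begin{multline}\label{mixed}
\Sigma_n[u]+\HH(V_r[s,y]\,|\,V_n[u])-\kappa\HH(E_r[s,y]\,|\,E_n[u])\\
\leq\Sigma_r[s,y]+\HH(u_o|V_r[s,y]).
\end{multline}
By the second property, the conditioning on the left increases to $\cU$
as $n\to\infty$. Given $\cU$ the states form a Markov chain on the tree,
by (\ref{post}). Let $z_r$ be the entropy of generation $r$ of the branch
at a matched half-edge, given $\cU$ and the earlier generations. From $r$
to $r+1$, $\HH(V_r[s,y]|\cU)$ grows by $2\kappa z_r$ and
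$\HH(E_r[s,y]|\cU)$ grows by $2z_r$. Their combination in (\ref{mixed})
therefore keeps its value at $r=1$. This value is
$\HH(s_o|\cU)-\kappa\II(s_i;s_j|\cU)$, where $i,j$ are the ends of an
edge. The last term of (\ref{mixed}) vanishes as $r\to\infty$, and
$\Sigma_r\leq\Sigma_1$. Hence
\begin{equation}\label{sigmau}
\Sigma[u]\leq\Sigma_1[s,y]-\HH(s_o|\cU)+\kappa\II(s_i;s_j|\cU).
\end{equation}

It remains to compute three terms. Put $z=\E\ln(Qm_{e'})(c_e)$. The
definition of the planted tree gives the first line below, and
(\ref{post}) for a single site gives the second. For the third, the two
states depend on each other only through $(c_e,c_{e'})$, whose law given
$\cU$ is $m_e(c)Q(c,c')m_{e'}(c')/(m_e\cdot Qm_{e'})$. In the last two
lines the normalizing constant is also the density of the fields with
respect to independent samples from $\pi$, which produces the function
$\Lambda$:
\begin{eqnarray*}
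\Sigma_1[s,y]&=&\HH(s,y)+d\,\hh(\gamma)-\kappa\II(\lambda),\\
\HH(s_o|\cU)&=&\HH(s|y)-2\kappa z+\cV,\\
\II(s_i;s_j|\cU)&=&\II(\lambda)+\cE-2z .
\end{eqnarray*}
So (\ref{sigmau}) reads
$\Sigma[u]\leq\HH(y)+d\,\hh(\gamma)-\cB_\theta(\pi)$. With
(\ref{witness}) this gives
$\liminf\DD_N\geq\cB_\theta(\pi)-\HH(y|\omega)$, and we take the
supremum. $\Box$

\medskip
In particular, by Lemmas \ref{upper} and \ref{lower}, the relative
entropy per site of the planted model itself converges to $\cJ(\cR)$.

\end{document}
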